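\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{\indent \sc Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\1{{\bf 1}}
\def\pf{\noindent{\it Proof.}\ }
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\bf \Large A negative lattice condition for coalescing random walks\\[2mm]
and the range of validity of Smoluchowski's law}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip6mm
{\it running head}: correlations of coalescing random walks

{\it key words}: coalescing random walks; voter model; correlation inequality; log-submodularity; Smoluchowski approximation; slow variation

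\vskip6mm

\begin{abstract}
For a system of coalescing Markov chains with arbitrary bounded jump rates we prove that the correlation functions are log-submodular. In particular the occupation variables remain negatively correlated when any finite set of sites is conditioned to be occupied. For transitive, doubly stochastic chains it follows that Smoluchowski's approximation errs on one side only, at every time and for correlations of every order. We then give a necessary and sufficient condition for the approximation of the density to be asymptotically correct. For a fixed chain the condition is slow variation of the expected collision time of two walks, and it also characterizes the exponential limit law for the voter cluster. No symmetry, transience or moment condition is imposed.
\end{abstract}

\section{Introduction}

Let $V$ be a countable set and $q(x,y)\geq 0$ $(x,y\in V)$ jump rates with $q(x,x)=0$. Put a particle at each site of a random set $\xi_0\subset V$, and let the particles move as independent Markov chains with rates $q$, except that two of them merge as soon as they meet. Denote by $\xi_t$ the set of sites occupied at time $t$. Our standing assumption is that

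\vskip2mm
1) \ $\sup_x\sum_y[q(x,y)+q(y,x)]<\infty$, and the events $\{x\in\xi_0\}$, $x\in V$, are independent.
\vskip2mm

\noindent Where the density of particles is concerned we require in addition that

\vskip2mm
2) \ the permutations of $V$ which leave $q$ invariant act transitively, and for all $x$
$$\sum_y q(x,y)=\sum_y q(y,x)=1,\qquad P[x\in\xi_0]=\theta\in(0,1].$$

\noindent The rates allowed in 2) include those of any random walk on a finite or countable group and of the simple random walk on any locally finite transitive graph.

Under 2) the density $p_t=P[x\in\xi_t]$ does not depend on $x$. Its derivative involves the two-point function, whose derivative involves the three-point function, and so on. The approximation that goes back to Smoluchowski \cite{Sm} replaces this infinite system by the single equation
\begin{equation}\label{smol}
\frac{dp_t}{dt}\approx-\gamma(t)\,p_t^2,
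\end{equation}
where $\gamma(t)$ is the probability that two walks started one step apart do not meet by time $t$. It is asymptotically correct for the simple random walk on $\Z^d$, $d\geq2$, and is off by a constant factor for $d=1$. The known justifications of (\ref{smol}) are limit theorems under sufficient conditions. They leave open whether its error has a definite sign, and for precisely which walks the error is negligible.

We answer both questions. The answers come from a correlation inequality valid under 1) alone: the function $S\mapsto P[S\subset\xi_t]$ is log-submodular (Theorem \ref{thm1}). This turns every equation of the infinite system into a closed differential inequality, and shows that (\ref{smol}) always holds with $\leq$ in place of $\approx$ (Theorem \ref{thm2}). A sharper three-point inequality measures the loss, and leads to a criterion for asymptotic equality that applies equally to a fixed chain and to a sequence of finite ones (Theorem \ref{thm3}).

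The proof of the inequality turns on two points. First, we ask for negative correlation under a family of {\it signed} weights, and for the events that disjoint {\it sets} are hit. Second, we show that this stronger property need only be checked for one pair of sets, which we may choose to contain the two sites involved in a jump. The reduction to two-site moves is that used by Borcea, Br\"and\'en and Liggett \cite{BBL} for the symmetric exclusion process. The idea of working on the region where a polynomial and all its derivatives are positive is taken from the theory of G{\aa}rding polynomials of Fang and Ma \cite{FM} (see also Scott and Sokal \cite{SS}). The passage from one pair to all pairs adapts an argument of Wagner and Wei \cite{WW} for stable polynomials.

Bramson and Griffeath \cite{BG}, building on a theorem of Sawyer \cite{Sa}, found the asymptotic form of $p_t$ on $\Z^d$ and the exponential limit law of the voter cluster for $d\geq 2$. Van den Berg and Kesten \cite{BK1}, \cite{BK2} justified the rate equation directly in dimensions $d\geq 3$. Their method was applied to multi-point correlations in \cite{LTZ} (the planar walk) and \cite{Yu} (heavy tailed walks on $\Z$). For symmetric transitive chains Hermon, Li, Yao and Zhang \cite{HLYZ} determined $p_t$ up to a constant factor. They obtained its asymptotic form on transient unimodular transitive graphs, and on finite graphs subject to transience-like conditions.

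As for correlation inequalities, the unconditional negative correlation is due to Arratia \cite{Ar}, and was extended in \cite{BK2} by means of Reimer's inequality. For balls thrown independently into urns, that is, for a single round of merging, the log-submodularity is contained in the work of Kahn and Neiman \cite{KN}; see Chan \cite{Ch} for more on that model and Pemantle \cite{Pe} for negative dependence in general. Nearest neighbour walks on $\Z$ have Pfaffian correlations \cite{GPTZ}. For general coalescing walks we know of no earlier inequality conditional on the presence of particles. The strong Rayleigh property of \cite{BBL}, which would supply one, fails (Remark \ref{rem1}).

\section{Statements of results}

We begin by fixing notation. For a finite set $S\subset V$ put
$$\rho_t(S)=P[S\subset\xi_t],$$
and write $\rho_t(x)$, $\rho_t(x,y)$, etc.\ when the elements of $S$ are listed. The sets $S\cup\{z\}$ and $S\setminus\{x\}$ are abbreviated to $S+z$ and $S-x$. The number of elements of $S$ is $|S|$, and $\1(\cdot)$ is the indicator of an event.

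There are three groups of results. Those of {\bf 2.1} need only the condition 1). In {\bf 2.2} and {\bf 2.3} the condition 2) is in force.

\vskip4mm
{\bf 2.1. Correlation inequalities.}

\begin{Thm}\label{thm1}
Let $A_i$, $i\in I$, be finitely many disjoint subsets of $V$, let $v_i\geq0$ and $t\geq0$, and put
$$F_J=E\prod_{i\in J}\big[v_i+\1(\xi_t\cap A_i\neq\emptyset)\big]\qquad (J\subset I).$$
Then $F_{J\cup K}F_{J\cap K}\leq F_JF_K$ for all $J,K\subset I$. In particular, for all finite $S,S'\subset V$,
\begin{equation}\label{NLC}
\rho_t(S\cup S')\,\rho_t(S\cap S')\leq\rho_t(S)\,\rho_t(S').
\end{equation}
\end{Thm}

By (\ref{NLC}) the conditional probability $P[z\in\xi_t\,|\,S\subset\xi_t]$, where defined, can only decrease when $S\subset V-z$ is enlarged. For three sites we have a more precise bound, which takes the form of a determinant.

\begin{Prop}\label{prop1}
Put $c_{xy}=\rho_t(x)\rho_t(y)-\rho_t(x,y)\geq 0$. For distinct $x,y,z$,
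$$\rho_t(x,y,z)\leq\det\begin{pmatrix}\rho_t(x)&\sqrt{c_{xy}}&\sqrt{c_{xz}}\\ \sqrt{c_{xy}}&\rho_t(y)&\sqrt{c_{yz}}\\ \sqrt{c_{xz}}&\sqrt{c_{yz}}&\rho_t(z)\end{pmatrix}.$$
\end{Prop}

The same method gives Newton's inequalities for the number of particles in a set.

\begin{Cor}\label{cor1}
Let $\Lambda\subset V$ have $n$ elements and put $Z=|\xi_t\cap\Lambda|$. Then the numbers $m_k=E\binom{Z}{k}\big/\binom nk$ satisfy $m_{k-1}m_{k+1}\leq m_k^2$ for $0<k<n$.
\end{Cor}

\begin{rem}\label{rem1}
Conditioning on a {\it vacant} site can produce positive correlation. Start with two particles. Let one jump to each of $x$ and $a$ at rate $R$, and the other to each of $y$ and $a$ at rate $R$. Let $q(a,z)=1$, all the remaining rates being zero, and take $t=\log2$. As $R\to\infty$, conditionally on $z\notin\xi_t$, each of $x$ and $y$ is occupied with probability tending to $3/5$, and both are with probability tending to $2/5>(3/5)^2$. Thus the law of $\xi_t$ need not be strongly Rayleigh.
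\end{rem}

\vskip2mm
{\bf 2.2. Smoluchowski's approximation as an inequality.}
\vskip2mm

By the {\it reversed walk} we mean the chain that jumps from $x$ to $z$ at rate $q(z,x)$. Let $\alpha_t(S)$ be the probability that independent reversed walks started at the sites of $S$ have no collision up to time $t$. Fix a site $o$ and define
$$\gamma(t)=\sum_z q(z,o)\,\alpha_t(o,z),\qquad \Gamma(t)=\int_0^t\gamma(s)\,ds.$$
Since $\gamma$ is non-increasing, $\Gamma$ is concave. The solution of (\ref{smol}), read as an equation with initial value $\theta$, is $\theta/[1+\theta\Gamma(t)]$.

\begin{Thm}\label{thm2}
{\rm (i)} For every finite $S\subset V$ and $0\leq s\leq t$,
\begin{equation}\label{eq2a}
p_t^{|S|}\alpha_t(S)\leq\rho_t(S)\leq p_{t-s}^{|S|}\alpha_s(S).
\end{equation}

{\rm (ii)} The function $1/p_t-\Gamma(t)$ is non-decreasing, and for all $t\geq 0$
\begin{equation}\label{eq2b}
\frac{\theta}{1+2\theta\Gamma(t)}\leq p_t\leq\frac{\theta}{1+\theta\Gamma(t)}.
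\end{equation}
\end{Thm}

The upper bound in (\ref{eq2a}) and the lower bound in (\ref{eq2b}) come from familiar arguments (cf.\ \cite{BG}, \cite{BK2}, \cite{LTZ}) and are included for comparison. It is the two opposite bounds that depend on Theorem \ref{thm1}.

Start a particle at every site. Let $C_t$ be the set of the starting points of those which are at $o$ at time $t$, and put $M_t=|C_t|$. Then $C_t$ is distributed as the voter model grown from the single site $o$ (see Appendix (A)), and for every $\theta$
\begin{equation}\label{dual}
p_t=1-E(1-\theta)^{M_t}.
\end{equation}

\begin{Prop}\label{prop2}
For $k\geq1$ and $t\geq 0$, $E\binom{M_t}{k}\leq\Gamma(t)^{k-1}$, with equality for $k=1,2$.
\end{Prop}

\begin{rem}\label{rem2}
Let $V$ be finite and $\theta=1$, and let $\tau$ be the meeting time of two independent walks with independent uniform starting points. Then $1+2\Gamma(t)=EM_t^2=|V|\,P[\tau\leq t]$, so that (\ref{eq2b}) gives
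$$1\leq P[\tau\leq t]\,E|\xi_t|\leq2.$$
For an irreducible chain the lower bound is approached as $t\to\infty$. By Theorem \ref{thm3} below the upper bound is approached on large complete graphs.
\end{rem}

\vskip2mm
{\bf 2.3. The criterion for asymptotic equality.}
\vskip2mm

Here we take $\theta=1$, so that $p_t=P[M_t>0]$.

\begin{Thm}\label{thm3}
Consider any sequence of systems satisfying {\rm 2)} with $\theta=1$, each given together with a time $T>0$; the dependence of $V$, $q$ and $T$ on the index is suppressed. Along the sequence the following are equivalent.

\vskip2mm
{\rm (a)} \ $p_T\,\Gamma(T)\to1$.

\vskip1mm
{\rm (b)} \ $\Gamma(T)\to\infty$ and $\Gamma(T/2)/\Gamma(T)\to1/2$.

\vskip1mm
{\rm (c)} \ The law of $p_TM_T$ given $M_T>0$ converges to the exponential law of mean one.
\end{Thm}

The main content of the theorem is the necessity of (b), a condition that concerns two walks only. For a fixed chain it can be put in a more familiar form. Let $u(t)$ be the probability that two independent reversed walks started at $o$ are at the same site at time $t$, and put
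$$G(t)=\int_0^tu(s)\,ds.$$

\begin{Cor}\label{cor2}
For a fixed system, each of {\rm (a)} and {\rm (c)} holds as $T\to\infty$ if and only if $G$ is slowly varying at infinity. In that case $\Gamma(t)\sim t/[2G(t)]$.
\end{Cor}

\begin{rem}\label{rem3}
For a random walk on $\Z^d$, $u(t)$ is the return probability at time $2t$ of the symmetrized walk. If the steps span at least two dimensions, then $u(t)=O(1/t)$ and $G$ is slowly varying. If $d=1$ and the steps are attracted to a stable law of index $\beta$, then $u$ is regularly varying of index $-1/\beta$ by the local limit theorem, so that (a) and (c) hold exactly when $\beta\leq1$. For the simple random walk on $\Z$ one has $p_t\Gamma(t)\to2/\pi$ by \cite{BG}.
\end{rem}

The proofs are arranged in four sections. Section 3 introduces the strengthened form of negative correlation and collects its formal properties. Section 4 shows that coalescence preserves it and derives the results of {\bf 2.1}. The results of {\bf 2.2} and {\bf 2.3} are proved in Sections 5 and 6, respectively. The Appendix contains (A) the graphical construction and (B) two facts on a pair of independent walks.

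\section{Preliminary lemmas}

In this section $\xi$ is an arbitrary random subset of $V$. By a {\it family} we mean a finite collection $(A_i)_{i\in I}$ of disjoint, possibly empty, subsets of $V$. Given a family put $\chi_i=\1(\xi\cap A_i\neq\emptyset)$, and for $J\subset I$ and $v\in\R^I$ define
$$F_J=F_J(v)=E\prod_{i\in J}(v_i+\chi_i),\qquad D_J=\{v:F_K(v)>0\ \mbox{ for all } K\subset J\},$$
with $F_\emptyset=1$. Both involve only the coordinates $v_i$, $i\in J$, and these may now be negative. For $v\in D_J$ and a bounded random variable $Z$ put
$$\av{Z}_J=\frac1{F_J}E\Big[Z\prod_{i\in J}(v_i+\chi_i)\Big].$$
This functional is linear and $\av{1}_J=1$, but it need not be positive. For distinct $i,j\notin J$ let
\begin{equation}\label{cij}
c^J_{ij}=\av{\chi_i}_J\av{\chi_j}_J-\av{\chi_i\chi_j}_J=\frac{F_{J+i}F_{J+j}-F_JF_{J+i+j}}{F_J^2}.
\end{equation}
The second equality holds because the middle expression is unchanged when constants are added to $\chi_i$ and $\chi_j$.

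We say that $\xi$ satisfies $(\mathrm R_n)$ if, for every family,
$$c^J_{ij}\geq0\ \mbox{ on } D_J\quad\mbox{whenever $|J|\leq n$ and $i,j\notin J$ are distinct}.$$
The condition $(\mathrm R_{-1})$ is void. If $(\mathrm R_n)$ holds for all $n$ we say that $\xi$ satisfies (R).

\begin{lem}\label{lem3.1}
Suppose $(\mathrm R_{n-1})$. Let $|J|\leq n$, $v\in D_J$ and $k\notin J$. Then

{\rm (i)} \ $\av{1-\chi_k}_J\geq0$;

{\rm (ii)} \ $v\in D_{J+k}$ if and only if $v_k+\av{\chi_k}_J>0$.
\end{lem}
\pf For $K\subset J$ we have $v\in D_K$ and $v_k+\av{\chi_k}_K=F_{K+k}/F_K$. If $l\in J\setminus K$, then $|K|\leq n-1$, and the inequality $c^K_{kl}\geq0$ reads $F_{K+l+k}/F_{K+l}\leq F_{K+k}/F_K$. Adding the elements of $J\setminus K$ one at a time we obtain
$$\av{\chi_k}_J\leq\av{\chi_k}_K\qquad(K\subset J).$$
The case $K=\emptyset$ gives (i). If $v_k+\av{\chi_k}_J>0$, the same inequality shows that $F_{K+k}>0$ for every $K\subset J$, so that $v\in D_{J+k}$. The converse is clear. \qed

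\begin{lem}\label{lem3.2}
Suppose $(\mathrm R_n)$. Let $|J|=n$ and let $i,j,k\notin J$ be distinct. For $v\in D_J$ put $\bar\chi_l=\chi_l-\av{\chi_l}_J$ and $\kappa=\av{\bar\chi_i\bar\chi_j\bar\chi_k}_J$. Then $c^{J+k}_{ij}\geq0$ on $D_{J+k}$ if and only if
\begin{equation}\label{kappa}
\kappa\leq2\sqrt{c^J_{ij}\,c^J_{ik}\,c^J_{jk}}\qquad\mbox{on } D_J.
\end{equation}
\end{lem}
\pf Fix the coordinates $v_l$, $l\in J$, of a point of $D_J$ and put $\zeta=v_k+\av{\chi_k}_J$. By Lemma \ref{lem3.1}(ii), $v\in D_{J+k}$ precisely when $\zeta>0$. In that case $\av{Z}_{J+k}=\av{Z}_J+\av{Z\bar\chi_k}_J/\zeta$, whence
$$\av{\bar\chi_i}_{J+k}=-c^J_{ik}/\zeta,\qquad \av{\bar\chi_j}_{J+k}=-c^J_{jk}/\zeta,\qquad \av{\bar\chi_i\bar\chi_j}_{J+k}=-c^J_{ij}+\kappa/\zeta.$$
Consequently
$$\zeta\, c^{J+k}_{ij}=c^J_{ij}\,\zeta+c^J_{ik}c^J_{jk}/\zeta-\kappa.$$
The three numbers $c^J$ are non-negative by $(\mathrm R_n)$, and neither they nor $\kappa$ depend on $v_k$. The infimum of the RHS over $\zeta>0$ is therefore $2(c^J_{ij}c^J_{ik}c^J_{jk})^{1/2}-\kappa$, also when some of them vanish. \qed

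\begin{lem}\label{lem3.3}
Suppose $(\mathrm R_{n-1})$, $n\geq0$. In a family with $|I|=n+2$ call a pair $\{i,j\}$ good if $c^J_{ij}\geq0$ on $D_J$ for $J=I\setminus\{i,j\}$. If one pair is good, then every pair is good.
\end{lem}
\pf For $n=0$ there is only one pair. For $n\geq1$ take distinct $i,j,k$ and apply Lemma \ref{lem3.2} to the set $I\setminus\{i,j,k\}$, which has $n-1$ elements. As (\ref{kappa}) is symmetric in $i,j,k$, the pair $\{i,j\}$ is good if and only if $\{i,k\}$ is. Any pair is obtained from any other by at most two such replacements. \qed

\begin{lem}\label{lem3.4}
Suppose that each $\xi^{(m)}$ satisfies {\rm (R)} and that $\xi^{(m)}\cap\Lambda$ converges in law to $\xi\cap\Lambda$ for every finite $\Lambda$. Then $\xi$ satisfies {\rm (R)}.
\end{lem}
\pf For a family of finite sets all the $F_K(v)$ converge. Since $D_J$ is defined by finitely many strict inequalities, a point of the region $D_J$ of $\xi$ lies in that of $\xi^{(m)}$ for large $m$, and $c^J_{ij}\geq0$ follows from (\ref{cij}) in the limit. For a general family apply the same argument to finite sets increasing to the $A_i$. \qed

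\section{Proof of Theorem \ref{thm1}, Proposition \ref{prop1} and Corollary \ref{cor1}}

Fix two sites $x,y$. Let $\varphi:V\to V$ be a random map, independent of $\xi$, which sends $\{x,y\}$ into itself and fixes every other site. We say that $\varphi(\xi)$ is obtained from $\xi$ by a {\it two-site move}.

\begin{lem}\label{lem4.1}
A two-site move preserves {\rm (R)}.
\end{lem}
\pf Let $\xi$ satisfy (R) and put $\xi'=\varphi(\xi)$. We prove $(\mathrm R_n)$ for $\xi'$ by induction on $n\geq 0$. Assume $(\mathrm R_{n-1})$ for $\xi'$. By Lemma \ref{lem3.3} it suffices to find, in each family with $|I|=n+2$, one pair which is good for $\xi'$.

At most two members of the family meet $\{x,y\}$. Choose $i\neq j$ so that none of the $A_l$, $l\in J:=I\setminus\{i,j\}$, does. The variables $\chi_l$, $l\in J$, are then the same for $\xi$ and $\xi'$, and so are $D_J$ and $\av{\cdot}_J$. Fix $v\in D_J$. For each possible value $f$ of $\varphi$ put
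$$a_f=\av{\1(\xi\cap f^{-1}A_i=\emptyset)}_J,\qquad b_f=\av{\1(\xi\cap f^{-1}A_j=\emptyset)}_J,$$
$$e_f=\av{\1(\xi\cap f^{-1}(A_i\cup A_j)=\emptyset)}_J.$$
The sets $f^{-1}A_i$, $f^{-1}A_j$ and $A_l$ $(l\in J)$ are disjoint. The middle expression in (\ref{cij}) is unchanged when $\chi_i,\chi_j$ are replaced by $1-\chi_i,1-\chi_j$. Hence (R) for $\xi$ and Lemma \ref{lem3.1}(i) give
$$e_f\leq a_fb_f\qquad\mbox{and}\qquad a_f,\,b_f,\,e_f\geq0.$$
Now $\xi'$ misses a set $A$ if and only if $\xi$ misses $\varphi^{-1}A$. By the independence of $\varphi$ and $\xi$, what we must show is
\begin{equation}\label{goal}
Ee_\varphi\leq (Ea_\varphi)(Eb_\varphi).
\end{equation}
If one of $A_i,A_j$ does not meet $\{x,y\}$, then one of $a_f,b_f$ does not depend on $f$, and (\ref{goal}) follows by averaging. Otherwise $\{x,y\}\subset A_i\cup A_j$, so that $f^{-1}(A_i\cup A_j)=A_i\cup A_j$ and $e_f=e$ does not depend on $f$. In this case Schwarz's inequality yields
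$$\sqrt e\leq E\sqrt{a_\varphi b_\varphi}\leq\sqrt{(Ea_\varphi)(Eb_\varphi)},$$
which is again (\ref{goal}). \qed

\begin{lem}\label{lem4.2}
Under the condition {\rm 1)}, $\xi_t$ satisfies {\rm (R)} for every $t\geq0$.
\end{lem}
\pf For $\xi_0$ the $\chi_i$ are independent, so that all the $c^J_{ij}$ vanish. Suppose first that only finitely many rates are non-zero. The process is then a finite Markov chain on the sites involved, the other sites being frozen. Its generator is a finite sum of the generators $\Omega_{xy}$ of the single jumps $x\to y$. The kernel $\exp(h\Omega_{xy})$ is the two-site move in which $\varphi$ sends both $x$ and $y$ to $y$ with probability $1-e^{-hq(x,y)}$ and is the identity otherwise. By the Lie--Trotter formula
$$\exp\Big(t\sum\Omega_{xy}\Big)=\lim_{m\to\infty}\Big[\prod\exp(t\Omega_{xy}/m)\Big]^m,$$
and Lemmas \ref{lem4.1} and \ref{lem3.4} apply. The general system is a limit of such systems in the sense of Lemma \ref{lem3.4}; see Appendix (A). \qed

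\vskip2mm
{\it Proof of Theorem \ref{thm1}.} If all the $v_i$ are positive, then $v\in D_I$. By Lemma \ref{lem4.2} and (\ref{cij}) the ratio $F_{J+i}/F_J$ is non-increasing in $J\subset I-i$. Add the elements of $K\setminus J$, in the same order, to $J$ and to $J\cap K$, and multiply the resulting ratios. This gives $F_{J\cup K}/F_J\leq F_K/F_{J\cap K}$. The case $v_i\geq0$ follows by continuity, and (\ref{NLC}) is the case of one-point sets with $v=0$. \qed

\vskip2mm
{\it Proof of Proposition \ref{prop1}.} Take the family $\{x\},\{y\},\{z\}$ and $J=\emptyset$. By Lemmas \ref{lem4.2} and \ref{lem3.2} we have $\kappa\leq2\sqrt{c_{xy}c_{xz}c_{yz}}$. Insert this in the identity
$$\rho_t(x,y,z)=\rho_t(x)\rho_t(y)\rho_t(z)-\rho_t(x)c_{yz}-\rho_t(y)c_{xz}-\rho_t(z)c_{xy}+\kappa.\eqno\qed$$

\vskip2mm
{\it Proof of Corollary \ref{cor1}.} Run repeatedly through the pairs of sites of $\Lambda$, each time exchanging the two sites with probability $1/2$. These are two-site moves, and their composition converges in law to a uniform permutation of $\Lambda$. Hence the image of $\xi_t$ under an independent uniform permutation of $\Lambda$ satisfies (R), and therefore (\ref{NLC}). This image contains a given $k$-element subset of $\Lambda$ with probability $m_k$. Apply (\ref{NLC}) to two such subsets having $k-1$ elements in common. \qed

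\section{Proof of Theorem \ref{thm2} and Proposition \ref{prop2}}

From now on the condition 2) is assumed. For a function $f$ of finite sets which is bounded on the sets of each fixed size, define
$$Lf(S)=\sum_{x\in S}\sum_{z\notin S}q(z,x)f(S-x+z)-|S|f(S),\qquad Bf(S)=\sum_{x\in S}\sum_{z\notin S}q(z,x)f(S+z).$$
On the sets of a fixed size, $L$ is the bounded generator of independent reversed walks killed at their first collision. Thus $Q_t=e^{tL}$ preserves positivity, $\alpha_t=Q_t1$ and $Q_s\alpha_t=\alpha_{t+s}$.

The event $\{S\subset\xi_t\}$ is destroyed by any jump from a site of $S$. It is created by a jump from $z\notin S$ to $x\in S$ when $S-x+z$ is occupied and $x$ is vacant, which has probability $\rho_t(S-x+z)-\rho_t(S+z)$. Hence
\begin{equation}\label{hier}
\frac{d}{dt}\rho_t=L\rho_t-B\rho_t.
\end{equation}
For $S=\{x\}$ the first term vanishes by 2), and (\ref{hier}) becomes
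\begin{equation}\label{one}
\frac{dp_t}{dt}=-\lambda_tp_t,\qquad \lambda_t=\frac1{p_t}\sum_zq(z,x)\rho_t(x,z).
\end{equation}
Here $p_t\geq\theta e^{-t}>0$, and $\lambda_t$ does not depend on $x$. We put
$$w(t)=1/p_t,\qquad g_t(S)=\rho_t(S)/p_t^{|S|}.$$
Then $g_0=1$, and $0\leq g_t\leq1$ by (\ref{NLC}). From (\ref{one}),
\begin{equation}\label{w'}
w'(t)=\sum_zq(z,o)\,g_t(o,z).
\end{equation}

\begin{lem}\label{lem5.1}
For $s,t\geq0$, \ $g_{t+s}\geq Q_sg_t$ and $\rho_{t+s}\leq Q_s\rho_t$.
\end{lem}
\pf For $x\in S$ and $z\notin S$, (\ref{NLC}) with $S'=\{x,z\}$ gives $\rho_t(S+z)\leq\rho_t(S)\rho_t(x,z)/p_t$. Multiplying by $q(z,x)$ and summing we find
$$0\leq B\rho_t(S)\leq|S|\lambda_t\rho_t(S).$$
By (\ref{hier}) and (\ref{one}), therefore, $d\rho_t/dt\leq L\rho_t$ and
$$\frac{d}{dt}g_t(S)=Lg_t(S)+p_t^{-|S|}\big[\,|S|\lambda_t\rho_t(S)-B\rho_t(S)\big]\geq Lg_t(S).$$
Both assertions follow by variation of constants and the positivity of $Q_s$. \qed

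\vskip2mm
A function of sets is called {\it invariant} if it is unchanged by the permutations in 2). The functions $\alpha_t$ and $g_t$ are invariant.

\begin{lem}\label{lem5.2}
$EM_s=1$, and for every bounded invariant function $f$ of two-element sets
\begin{equation}\label{pair}
E\sum_{S\subset C_s,\,|S|=2}f(S)=\int_0^s\sum_zq(z,o)\,Q_rf(o,z)\,dr.
\end{equation}
In particular for $f=\alpha_t$ the two sides equal $\Gamma(t+s)-\Gamma(t)$, and $E\binom{M_s}2=\Gamma(s)$.
\end{lem}
\pf Let $P_t(x,y)$ be the transition function of one particle. By 2) its columns sum to one, whence $EM_s=\sum_xP_s(x,o)=1$. The generator of two independent particles killed at their first collision is the transpose of $L$. A two-element set $S$ lies in $C_s$ if and only if its particles merge through a jump $z\to x$ at some time $r\leq s$ and then travel from $x$ to $o$. Therefore
$$P[S\subset C_s]=\int_0^s\sum_{x,z}Q_r(\{x,z\},S)\,q(z,x)\,P_{s-r}(x,o)\,dr.$$
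Multiply by $f(S)$ and sum over $S$. Since $\sum_zq(z,x)Q_rf(x,z)$ does not depend on $x$, the sum over $x$ can be carried out, and (\ref{pair}) results. \qed

\vskip2mm
Take $C_s$ independent of $\xi_t$ and put
$$N=|\xi_t\cap C_s|,\qquad H_k(t,s)=E\sum_{S\subset C_s,\,|S|=k}g_t(S).$$
By the graphical construction, applied to the time interval $[t,t+s]$,
\begin{equation}\label{N}
p_{t+s}=P[N\geq1],\qquad E\binom Nk=p_t^kH_k(t,s),\qquad H_1(t,s)=1.
\end{equation}

\begin{lem}\label{lem5.3}
For $s,t\geq0$,

{\rm (i)} \ \ $w(t+s)-w(t)\geq H_2(t,s)\geq\Gamma(t+s)-\Gamma(t)$;

{\rm (ii)} \ $w(t+s)\geq\Gamma(s)+\frac12w(t)$;

{\rm (iii)} $w(t+s)-w(t)\leq\Gamma(s)\min\{2,\,1+2\Gamma(s)/w(t)\}$.
\end{lem}
\pf Integrate (\ref{w'}) over $[t,t+s]$, and use $g_{t+r}\geq Q_rg_t$ together with (\ref{pair}). This gives the first inequality of (i). The second follows from $g_t\geq Q_tg_0=\alpha_t$ and Lemma \ref{lem5.2}.

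Write $p=p_t$ and $H_2=H_2(t,s)$. Since $E[N\,|\,C_s]=pM_s$,
$$p+2p^2H_2=EN^2\geq p^2EM_s^2\geq2p^2\Gamma(s).$$
Thus $H_2\geq\Gamma(s)-\frac12w(t)$, and (ii) follows from (i).

Finally $H_2\leq\Gamma(s)$, because $g_t\leq1$. The inequality $P[N\geq1]\geq(EN)^2/EN^2$ then gives $w(t+s)\leq w(t)+2\Gamma(s)$. Also $p_{t+s}\geq EN-E\binom N2\geq p-p^2\Gamma(s)$, so that
$$w(t+s)-w(t)=(p-p_{t+s})\,w(t)\,w(t+s)\leq\Gamma(s)\,w(t+s)/w(t).$$
These two bounds yield (iii). \qed

\vskip2mm
{\it Proof of Theorem \ref{thm2}.} By Lemma \ref{lem5.1}, $g_t\geq\alpha_t$ and $\rho_t(S)\leq Q_s\rho_{t-s}(S)\leq p_{t-s}^{|S|}\alpha_s(S)$. This is (i). Lemma \ref{lem5.3}(i) says that $w-\Gamma$ is non-decreasing, and $w(0)=1/\theta$ then gives the upper bound in (\ref{eq2b}). The lower bound is Lemma \ref{lem5.3}(iii) with $t=0$. \qed

\vskip2mm
{\it Proof of Proposition \ref{prop2}.} The cases $k=1,2$ are in Lemma \ref{lem5.2}. Define functions of finite sets by
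$$b^0_t=\alpha_t,\qquad b^n_t=\int_0^tQ_{t-r}Bb^{n-1}_r\,dr\quad(n\geq1).$$
By (\ref{hier}), $\rho_t(S)=\theta^{|S|}\alpha_t(S)-\int_0^tQ_{t-r}B\rho_r(S)\,dr$. Iterating this and using $0\leq\rho_r(S')\leq\theta^{|S'|}$ we obtain, for fixed $t$, $S$ and $n$,
\begin{equation}\label{exp}
\rho_t(S)=\sum_{j=0}^n(-1)^j\theta^{|S|+j}b^j_t(S)+O(\theta^{|S|+n+1})\qquad(\theta\downarrow0).
\end{equation}
All moments of $M_t$ are finite (Appendix (A)), so comparison of (\ref{exp}) with the expansion of (\ref{dual}) shows that $E\binom{M_t}{n+1}=b^n_t(\{o\})$.

By (\ref{exp}) we also have $\alpha_t(S)=\lim_{\theta\downarrow0}\theta^{-|S|}\rho_t(S)$. Hence $\alpha_t$ satisfies (\ref{NLC}). As $\alpha_t=1$ on one-point sets, it follows as in the proof of Lemma \ref{lem5.1} that $B\alpha_t(S)\leq|S|\gamma(t)\alpha_t(S)$. We claim that for $|S|=m\geq 1$
$$b^n_t(S)\leq\binom{m+n-1}{n}\Gamma(t)^n\alpha_t(S).$$
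This is trivial for $n=0$. If it holds for $n-1$ and all $m$, then, since $Q_{t-r}\alpha_r=\alpha_t$,
$$b^n_t(S)\leq m\binom{m+n-1}{n-1}\alpha_t(S)\int_0^t\Gamma(r)^{n-1}\gamma(r)\,dr=\binom{m+n-1}{n}\Gamma(t)^n\alpha_t(S).$$
The claim is proved, and the case $m=1$ is the assertion of the proposition. \qed

\section{Proof of Theorem \ref{thm3} and Corollary \ref{cor2}}

In the proof of the theorem all limits and $o(1)$ terms refer to the given sequence. We write $\ell(t)=\Gamma(t)/t$, which is non-increasing.

\begin{lem}\label{lem6.1}
{\rm (b)} implies {\rm (c)}, and {\rm (c)} implies {\rm (a)}.
\end{lem}
\pf Suppose (b). The function $a\mapsto\Gamma(aT)/\Gamma(T)-a$ is concave on $[0,1]$ and vanishes at both ends. It therefore lies between zero and twice its value at $1/2$, so that $\Gamma(aT)/\Gamma(T)\to a$ for each $a$. For the moment let the initial density $\theta$ be arbitrary. Fix an integer $m$ and put $s=T/m$. By Lemma \ref{lem5.3}(i), (iii) and the bound $w(ks)\geq\Gamma(ks)$,
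$$\Gamma(T)\leq w(T)-\frac1\theta\leq\Gamma(s)\bigg[2+\sum_{k=1}^{m-1}\Big(1+\frac{2\Gamma(s)}{\Gamma(ks)}\Big)\bigg].$$
The RHS does not involve $\theta$, and its ratio to $\Gamma(T)$ tends to $m^{-1}[m+1+2\sum_{k<m}k^{-1}]$. Since $m$ is arbitrary,
\begin{equation}\label{unif}
w(T)=1/\theta+\Gamma(T)\{1+o(1)\}\qquad\mbox{uniformly in }\theta\in(0,1].
\end{equation}
Let $p=P[M_T>0]$ be the density for $\theta=1$. Then $p\,\Gamma(T)\to1$ and $p\to0$. For $\lambda>0$ apply (\ref{dual}) and (\ref{unif}) with $\theta=1-e^{-\lambda p}$. We obtain
$$E[1-e^{-\lambda pM_T}\,|\,M_T>0]=\frac1{p/\theta+p\,\Gamma(T)\{1+o(1)\}}\longrightarrow\frac{\lambda}{1+\lambda},$$
which proves (c).

Suppose (c). Then $p\to0$, since $pM_T\geq p$ on $\{M_T>0\}$. By Proposition \ref{prop2} and (\ref{eq2b}),
$$E[(pM_T)^3\,|\,M_T>0]=p^2EM_T^3\leq p^2\,[\,6\Gamma(T)^2+6\Gamma(T)+1]\leq6.$$
Hence the conditional second moment, which equals $p\,[1+2\Gamma(T)]$, converges to that of the exponential law, namely $2$. This gives (a). \qed

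\vskip2mm
It remains to prove the converse, for which we use Proposition \ref{prop1}. In the present setting it reads
\begin{equation}\label{g3}
g_t(x,y,z)\leq1-h_{xy}-h_{xz}-h_{yz}+2\sqrt{h_{xy}h_{xz}h_{yz}},\qquad h_{xy}=1-g_t(x,y).
\end{equation}
When the three $h$'s have a common value $\mu\in(0,1)$, the RHS is strictly smaller than the bound $(1-\mu)^2$ used in Lemma \ref{lem5.1}. We show that if (a) holds and (b) fails, then this situation occurs on a suitable time scale and produces a loss incompatible with (a).

\begin{lem}\label{lem6.2}
{\rm (a)} implies {\rm (b)}.
\end{lem}
\pf Suppose (a). By Theorem \ref{thm2}(ii),
\begin{equation}\label{tight}
1\leq w(t)-\Gamma(t)\leq w(T)-\Gamma(T)=o(\Gamma(T))\qquad(0\leq t\leq T).
\end{equation}
In particular $\Gamma(T)\to\infty$. If (b) fails, we may assume, after passing to a subsequence, that
$$\Gamma(T/2)\geq(\tfrac12+\eta)\Gamma(T)$$
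for a constant $0<\eta\leq1/4$. Fix an integer $m$ so large that
\begin{equation}\label{m}
2^{-m}\leq\eta/240\qquad\mbox{and}\qquad 31\,\eta^{-3/2}m^{-1/2}\leq\eta/60.
\end{equation}
The inequalities below are meant for all sufficiently late terms of the sequence.

\vskip2mm
{\sc Step 1} (choice of two times). Put $r=(1-\eta)T$. Since
$$(\tfrac12-\eta)T\gamma(r)\leq\Gamma(r)-\Gamma(T/2)\leq(\tfrac12-\eta)\Gamma(T),$$
we have $\gamma(r)\leq\ell(T)$. Let $s=2^{-j}T$ with $m<j\leq2m$, so that $r+s\leq T$, and define $\mu$ by
$$\Gamma(r+s)-\Gamma(r)=(1-\mu)\Gamma(s).$$
By concavity $\Gamma(s)\geq4^{-m}\Gamma(T)$. Thus $\Gamma(s)\to\infty$, and by (\ref{tight})
\begin{equation}\label{incr}
w(r+s)-w(r)=\{1-\mu+o(1)\}\Gamma(s).
\end{equation}
Lemma \ref{lem5.3}(ii) gives $w(r+s)\geq\Gamma(r)+\frac12w(s)\geq\Gamma(r)+\frac12\Gamma(s)$, which together with (\ref{tight}) shows that $1-\mu\geq\frac12-o(1)$. On the other hand
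$$1-\mu\leq\frac{\gamma(r)}{\ell(s)}\leq\frac{\ell(T)}{\ell(s)}\leq\frac{\ell(T)}{\ell(T/2)}\leq\frac1{1+2\eta}.$$
It follows that
\begin{equation}\label{mu}
\eta\leq\mu\leq2/3\qquad\mbox{and}\qquad\ell(s)\leq3\ell(T).
\end{equation}
For $j=2m$ the last bound implies $\ell(2^{-2m}T)\leq3\ell(2^{-m}T)$. Hence there is a $j$ with $m<j\leq2m$ for which $\ell(2s)\geq3^{-1/m}\ell(s)$. We use this $j$ from now on. Then
\begin{equation}\label{delta}
\delta:=2-\Gamma(2s)/\Gamma(s)\leq2(1-3^{-1/m})\leq3/m.
\end{equation}

\vskip2mm
{\sc Step 2} (the pair correlation is almost constant on $C_s$). By Lemma \ref{lem5.2}, $\nu(S)=P[S\subset C_s]/\Gamma(s)$ defines a probability measure on two-element sets. Writing $\nu(f)$ for the integral of $f$, we have by the same lemma
$$\nu(1-\alpha_r)=\mu,\qquad\nu(1-\alpha_s)=\delta.$$
Let $h=1-g_r$ on two-element sets, so that $0\leq h\leq1-\alpha_r$. Since $H_2(r,s)=\Gamma(s)\nu(g_r)$, Lemma \ref{lem5.3}(i) and (\ref{incr}) show that $\nu(h)=\mu+o(1)$.

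As $s\gamma(r)\geq(1-\mu)\Gamma(s)$ and $\Gamma(s)\to\infty$, the inequality (\ref{B3}) of the Appendix gives
$$h\leq1-\alpha_r\leq(1-\alpha_s)+\mu+o(1)$$
uniformly on two-element sets. Thus $\nu((h-\mu)_+)\leq\delta+o(1)$, and by (\ref{delta})
\begin{equation}\label{conc}
\nu(|h-\mu|)=2\nu((h-\mu)_+)-\nu(h-\mu)\leq7/m.
\end{equation}

\vskip2mm
{\sc Step 3} (an upper bound of $H_3$). For $h_1,h_2,h_3\in[0,1]$,
$$\big|\sqrt{h_1h_2h_3}-\mu^{3/2}\big|\leq\mu^{-3/2}|h_1h_2h_3-\mu^3|\leq\eta^{-3/2}\sum_i|h_i-\mu|.$$
Hence by (\ref{g3}), for every three-element set $S$,
$$g_r(S)\leq(1-3\mu+2\mu^{3/2})+3\eta^{-3/2}\sum_{S'\subset S,\,|S'|=2}|h(S')-\mu|.$$
We sum this over $S\subset C_s$ and take expectations. The first term on the RHS equals $(1-\sqrt\mu)^2(1+2\sqrt\mu)\geq0$, and $E\binom{M_s}3\leq\Gamma(s)^2$ by Proposition \ref{prop2}. In the second term each pair $S'\subset C_s$ is counted $M_s-2$ times. By Proposition \ref{prop2} again,
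$$E\Big[\binom{M_s}2(M_s-2)^2\Big]=12E\binom{M_s}4+3E\binom{M_s}3\leq15\,\Gamma(s)^3.$$
Schwarz's inequality, the bound $|h-\mu|\leq1$ and (\ref{conc}) therefore give
$$E\sum_{S'\subset C_s,\,|S'|=2}(M_s-2)|h(S')-\mu|\leq\sqrt{105/m}\;\Gamma(s)^2.$$
By (\ref{mu}), $(1-\mu)^2-(1-3\mu+2\mu^{3/2})=\mu(1-\sqrt\mu)^2\geq\eta/30$. As $3\sqrt{105}<31$, the choice (\ref{m}) now yields
\begin{equation}\label{H3}
H_3(r,s)\leq\big[(1-\mu)^2-\eta/60\big]\Gamma(s)^2.
\end{equation}

\vskip2mm
{\sc Step 4} (conclusion). Put $\varepsilon=p_r\Gamma(s)$ and $a=(1-\mu)\varepsilon$. By (\ref{tight}), (\ref{mu}) and (\ref{m}),
\begin{equation}\label{eps}
4^{-m}\{1-o(1)\}\leq\varepsilon\leq\frac{\Gamma(s)}{\Gamma(r)}\leq\frac{3s}{r}\leq2^{1-m}\leq\frac{\eta}{120}.
\end{equation}
Apply Bonferroni's inequality $\1(N\geq1)\leq N-\binom N2+\binom N3$ in (\ref{N}) with $t=r$. Using $H_2(r,s)\geq(1-\mu)\Gamma(s)$ and (\ref{H3}) we find
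$$p_{r+s}/p_r\leq1-a+a^2-\eta\varepsilon^2/60.$$
On the other hand (\ref{incr}) gives
$$p_{r+s}/p_r=\frac1{1+a+o(1)}\geq1-a+a^2-\varepsilon^3-o(1).$$
Hence $\varepsilon^2(\eta/60-\varepsilon)\leq o(1)$, which contradicts (\ref{eps}). \qed

\vskip2mm
Lemmas \ref{lem6.1} and \ref{lem6.2} together prove Theorem \ref{thm3}.

\vskip2mm
{\it Proof of Corollary \ref{cor2}.} Since $\ell$ is monotone, (b) holds as $T\to\infty$ if and only if $\ell$ is slowly varying. We use Karamata's Tauberian theorem \cite[Theorem 1.7.1]{BGT} in the following form. Let $f\geq0$ have Laplace transform $\hat f$, let $k\in\{0,1\}$ and let $l$ be slowly varying. Then, as $t\to\infty$, $\int_0^tf\sim t^kl(t)$ if and only if $\hat f(1/t)\sim t^kl(t)$. By (\ref{B2}),
$$\hat u(1/t)\,[1+2\hat\gamma(1/t)]=t.$$
If $\ell$ is slowly varying, then $\hat\gamma(1/t)\sim t\ell(t)\to\infty$, so that $\hat u(1/t)\sim1/[2\ell(t)]$ and $G(t)\sim1/[2\ell(t)]$. Conversely, if $G$ is slowly varying, then $\hat u(1/t)\sim G(t)$, so that $\hat\gamma(1/t)\sim t/[2G(t)]$ and $\Gamma(t)\sim t/[2G(t)]$. The corollary now follows from Theorem \ref{thm3}. \qed

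\section{Appendix}

(A) We recall the graphical construction under the condition 1). For each ordered pair $(x,y)$, independently, draw arrows from $x$ to $y$ at the times of a Poisson process of rate $q(x,y)$. A particle follows every arrow leaving its site. Let $\Phi_{s,t}(x)$ be the position at time $t$ of the path which is at $x$ at time $s$. Then $\xi_t=\Phi_{0,t}(\xi_0)$ and $C_t=\Phi_{0,t}^{-1}(\{o\})$, and the maps belonging to disjoint time intervals are independent. This gives (\ref{dual}) and (\ref{N}).

For a finite set $A$ the process $\Phi_{t-s,t}^{-1}(A)$, $0\leq s\leq t$, is the voter model started from $A$. It changes by one site at a time, and only at arrows with an end in the current set. By 1) such arrows occur at a rate at most a constant times the size of the set. Comparison with a Yule process shows that the size has finite moments of all orders, and that only finitely many arrows are encountered up to time $t$.

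Now retain only the arrows with both ends in a finite set $\Lambda$. As soon as $\Lambda$ contains the ends of all the arrows encountered, the set $\xi_t\cap A$ is not affected by this truncation. Letting $\Lambda\uparrow V$ we obtain the approximation used in Lemma \ref{lem4.2}.

\vskip4mm
(B) Assume 2), and let $X$ and $Y$ be independent reversed walks, not stopped when they meet. For $0\leq s\leq r$ let $\psi(a,b)$ be the probability that they are together at some time in $[s,r]$, given that they start at $a$ and $b$.

First let both start at $o$. While together at a site $x$, they separate into the pair $\{x,z\}$ at rate $2q(z,x)$. Decomposing according to the last separation before time $s$, and using transitivity, we obtain
\begin{equation}\label{B1}
1-\psi(o,o)=2\int_0^su(t)\gamma(r-t)\,dt\geq2G(s)\gamma(r).
\end{equation}
For $r=s$ the equality in (\ref{B1}) is the renewal equation
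\begin{equation}\label{B2}
1=u(s)+2\int_0^su(t)\gamma(s-t)\,dt.
\end{equation}
On integrating it we find
$$s=G(s)+2\int_0^su(t)\Gamma(s-t)\,dt\leq G(s)[1+2\Gamma(s)].$$

Next we show that $\psi(a,b)\leq\psi(o,o)$. Let $\Phi^*$ be the map $\Phi_{0,r-s}$ of (A) constructed from the reversed rates. Two reversed walks started at $x$ and $y$ meet by time $r-s$ with probability $P[\Phi^*(x)=\Phi^*(y)]$. Hence
$$\psi(a,b)=E\sum_zW_a(z)W_b(z),\qquad W_a(z)=\sum_xP[X_s=x\,|\,X_0=a]\,\1(\Phi^*(x)=z).$$
By Schwarz's inequality and transitivity, $\psi(a,b)\leq\sqrt{\psi(a,a)\psi(b,b)}=\psi(o,o)$.

Two walks that meet by time $r$ do so either by time $s$ or during $[s,r]$. Combining the bounds above we conclude that for $a\neq b$
\begin{equation}\label{B3}
1-\alpha_r(a,b)\leq[1-\alpha_s(a,b)]+1-\frac{2s\gamma(r)}{1+2\Gamma(s)}.
\end{equation}

\end{document}
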